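# Twisted commutators in finite simple groups and Ore's property

Claude

*Autonomous unpublished manuscript*

## Introduction

Ore's conjecture [O] asserts that every element of a finite nonabelian simple group $S$ is a commutator. It was proved in [LOST], after the groups of Lie type over fields with more than 8 elements had been treated in [EG]. This does not suffice for a group which merely has $S$ as a composition factor. To lift a commutator through $S$ one has to solve the twisted equation $g=x^{-1}y^{-1}x^\alpha y^\beta$, where $\alpha,\beta$ are prescribed automorphisms of $S$. Nikolov and Segal [NS] showed that every element of $S$ is a product of $D$ such expressions, for an unspecified absolute constant $D$. Nikolov [N] showed that finite groups without abelian composition factors have bounded commutator width. The special equation which expresses that two commuting outer automorphisms have commuting representatives was solved in [CLN].

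Here we prove that a single twisted commutator suffices for all but finitely many $S$ (see Theorem 1.2). Consequently every element of a finite group whose composition factors are nonabelian and sufficiently large is a commutator. The same holds for every element of the derived group of a sufficiently large almost simple group. We do not determine the finite set of possible exceptions; it may be empty.

The passage to a Levi subgroup follows [EG], where it is combined with a theorem of Lev [Le] on matrices with eigenvalues in the ground field. We replace that theorem by Proposition 2.2, which holds over every finite field and uses the character bound of [LT1]. For products of two classes over small fields in the untwisted case see [LT1], [LT2], [Ni], [LWZ].

## Contents

1. Statement of the results.
2. Constructing factorizations in $GL_m(Q)$.
3. Proof of Theorem 1.2.
4. Proof of Corollaries 1.3 and 1.4.

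## 1. Statement of the results

**1.1.** In any group we write $x^y=y^{-1}xy$ and $[x,y]=x^{-1}x^y$. If $X$ is a subgroup, $x\sim_Xx'$ means that $x'=x^y$ for some $y\in X$.

Let $S$ be a finite nonabelian simple group, viewed as a normal subgroup of $A=\mathrm{Aut}(S)$. For $a,b\in A$ put
$$\mathcal K(a,b)=\{[x,y];\ x\in aS,\ y\in bS\}.$$
This subset of $[a,b]S$ is stable under conjugation by $S$. Let $\mathcal E$ be the set of isomorphism classes of those $S$ for which $\mathcal K(a,b)\ne[a,b]S$ for some $a,b\in A$.

The formulas $\alpha=b^a$, $\beta=(a^{-1})^\alpha$ define a bijection $(a,b)\mapsto(\alpha,\beta)$ of $A\times A$, and
$$[ax,\,by^{a^{-1}}]=x^{-1}y^{-1}x^\alpha y^\beta\,[a,b]\qquad(x,y\in S).$$
Thus $S\notin\mathcal E$ if and only if, for all $\alpha,\beta\in A$, every element of $S$ has the form $x^{-1}y^{-1}x^\alpha y^\beta$ with $x,y\in S$.

**Theorem 1.2.** *The set $\mathcal E$ is finite. It contains no alternating group of degree $\neq6$.*

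**Corollary 1.3.** *Let $N$ be a normal subgroup of a finite group $G$. Assume that the composition factors of $N$ are nonabelian and not in $\mathcal E$. Then for all $a,b\in G$ we have*
$$\{[x,y];\ x\in aN,\ y\in bN\}=[a,b]N.$$
*In particular, $g\in G$ is a commutator if and only if its image in $G/N$ is one. If $N=G$, every element of $G$ is a commutator.*

**Corollary 1.4.** *If $S\notin\mathcal E$ and $S\subset G\subset\mathrm{Aut}(S)$, then every element of $[G,G]$ is a commutator in $G$.*

Theorem 1.2 will be proved in §3, using the classification of finite simple groups. The rest of this section consists of preparations.

**1.5.** Since $[x,y]=[yx,y]=[x,xy]$, we have

(a) $\mathcal K(a,b)=\mathcal K(b^ia,b)=\mathcal K(a,a^ib)$ for all $i\in\mathbf Z$.

Suppose that $A_0\supset S$ is a normal subgroup of $A$ with cyclic quotient. By the Euclidean algorithm, the substitutions (a) bring any pair $(a,b)$ to one with $a\in A_0$.

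The main theorem of [CLN] states that if $S\subset G\subset A$ and $G/S$ is abelian, then $G=SG_1$ for some abelian subgroup $G_1$. Applying it to $G=\langle S,a,b\rangle$ gives:

(b) *If $1\in[a,b]S$ then $1\in\mathcal K(a,b)$.*

The next lemma is a twisted form of an argument in [EG].

**Lemma 1.6.** *Let $V^+,V^-$ be subgroups of $S$, both normalized by $z\in aS$ and by $y\in bS$. Assume that $z$ centralizes no element $\ne1$ of $V^+$ or of $V^-$. Then $V^-[z,y]V^+\subset\mathcal K(a,b)$.*

The map $V^-\to zV^-$, $v\mapsto z^v$, is injective, hence bijective. Similarly every element of $z^yV^+$ is $V^+$-conjugate to $z^y$. Given $v^\pm\in V^\pm$, put $x=z(v^-)^{-1}$ and $x'=z^yv^+$. Then $x\in aS$, and $x'=x^{y'}$ for some $y'\in bS$. Hence $v^-[z,y]v^+=x^{-1}x'=[x,y']$, as required.

We also need the usual norm argument for factors which are permuted cyclically.

**Lemma 1.7.** *Let $c$ be an element and $X_0$ a subgroup of some group, and let $r\ge2$. Assume that the groups $X_i=X_0^{c^i}$ $(0\le i<r)$ commute with one another and that $c^r$ normalizes $X_0$. Let $Y=X_0\cdots X_{r-1}$.*

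(a) *If $x_i\in X_i$, then $cx_0x_1\cdots x_{r-1}\sim_Y cw$, where $w=x_1^{c^{r-1}}\cdots x_{r-1}^{c}x_0\in X_0$.*

(b) *If $w,w'\in X_0$ and $c^rw\sim_{X_0}c^rw'$, then $cw\sim_Ycw'$.*

For $s,x\in Y$ we have $csx\sim_Yxcs=cx^cs$. We use this to move the factor lying in $X_1$ into $X_2$, then the resulting factor in $X_2$ into $X_3$, and so on until we reach $X_0$. This gives (a).

In (b) we have $w'=(v^{-1})^{c^r}wv$ for some $v\in X_0$. Now $(cw)^v=c\cdot wv\cdot(v^{-1})^c$, and this is $Y$-conjugate to $cw'$ by (a).

## 2. Constructing factorizations in $GL_m(Q)$

**2.1.** Let $q$ be a prime power and $\mathbf k$ an algebraic closure of $\mathbf F_q$. Let $Q$ be $q$ or $q^2$. Denote by $\mathcal P_m$ the set of monic squarefree polynomials $f$ of degree $m$ over $\mathbf F_Q$ with $f(0)\ne0$.

For $f\in\mathcal P_m$ let $C_f$ be the set of matrices over $\mathbf F_Q$ with characteristic polynomial $f$. This is a conjugacy class of $GL_m(Q)$. The centralizer of one of its elements is a product of multiplicative groups of finite fields, so the determinant maps it onto $\mathbf F_Q^*$. Hence:

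(a) *$C_f$ is a single orbit under conjugation by $SL_m(Q)$.*

Two elements of $\mathcal P_m$ have the *same type* if the lists of degrees of their irreducible factors coincide. For $\mathcal C\subset\mathbf k^*$, we say that $f$ *avoids* $\mathcal C$ if $\mu\notin\mathcal C$ and $\mu\nu^q\notin\mathcal C$ for all roots $\mu,\nu$ of $f$, distinct or not. When $Q=q$, the second condition says that no product of two roots is in $\mathcal C$.

**Proposition 2.2.** *There is an absolute constant $m_0$ with the following property. Let $m\ge m_0$, let $\mathcal C\subset\mathbf k^*$ have at most $6$ elements, and let $\delta\in\mathbf F_Q^*$. For any nonscalar $M\in GL_m(Q)$ there exists $f\in\mathcal P_m$ such that:*

(i) *$f$ avoids $\mathcal C$, and the elements of $C_f$ have determinant $\delta$;*

(ii) *$M\in C_f^{-1}C_{f'}$ for every $f'\in\mathcal P_m$ of the same type as $f$ with $f'(0)/f(0)=\det M$.*

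The proof is completed in 2.7. It distinguishes two cases, according to whether or not $M$ differs from a scalar by a matrix of small rank. We start from Levelt's observation on companion matrices (see [BH]).

**Lemma 2.3.** *Let $f,f'\in\mathcal P_m$, with $f$ reducible. If $M-1$ has rank $1$ and $\det M=f'(0)/f(0)$, then $M\in C_f^{-1}C_{f'}$.*

The matrices $M$ in question form one conjugacy class, so it is enough to find one of them in $C_f^{-1}C_{f'}$.

If $f\ne f'$, the companion matrices $z,z'$ of $f,f'$ differ in exactly one column. We take $z^{-1}z'$.

If $f=f'$, choose $z\in C_f$ block diagonal with two blocks. Let $M$ be block upper unitriangular, with off-diagonal block of rank $1$. Then $zM\in C_f$. This completes the proof.

For $M\ne1$ in $GL(W)$, where $W=\mathbf F_Q^m$, let $s(M)$ be the rank of $M-1$. Put $c(M)=2s(M)-1$ if $M$ acts as a scalar on $W/\ker(M-1)$, and $c(M)=2s(M)-2$ otherwise. In both cases $c(M)\ge1$. The following lemma is a block analogue of Sourour's factorization [So].

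**Lemma 2.4.** *Let $M\in GL(W)-\{1\}$ and $k\ge c(M)$. Let $f=f_1\cdots f_k$ and $f'=f'_1\cdots f'_k$ be in $\mathcal P_m$. Assume that all $f_i,f'_i$ are monic, that each $f_i$ is reducible, and that $\deg f_i=\deg f'_i\ge2s(M)$. If $\det M=f'(0)/f(0)$, then $M\in C_f^{-1}C_{f'}$.*

We use induction on $c(M)$. Put $s=s(M)$ and $K=\ker(M-1)$. If $s=1$ we apply 2.3. Assume that $s\ge2$, so that $k\ge2$ and $m\ge4s$. Let $\delta=f'_1(0)/f_1(0)$ and $m_1=\deg f_1$. We claim:

(a) *There exist a vector $u\ne0$ and a linear form $\phi\ne0$ such that the map $r:x\mapsto x+\phi(x)u$ has determinant $\delta$, and $M'=r^{-1}M$ satisfies*
$$1\le s(M')\le s,\qquad c(M')<c(M),\qquad u\notin\mathrm{im}(M'-1).$$

Suppose first that $M$ is not scalar on $W/K$. Choose $x$ such that $x,Mx$ are linearly independent modulo $K$. Choose $\phi$ with $\phi(K)=0$, $\phi(x)=1$ and $\phi(Mx)=\delta$, and put $u=Mx-x$. Then $\det r=1+\phi(u)=\delta$, and $M'$ fixes $x$ and every vector of $K$. Moreover
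$$\mathrm{im}(M-1)\subset\mathbf F_Qu+\mathrm{im}(M'-1).$$
Hence $s(M')=s-1$ and $u\notin\mathrm{im}(M'-1)$. Also $c(M')\le2s-3<c(M)$.

Suppose next that $M$ is scalar on $W/K$. A vector space is never the union of two proper subspaces, so we can choose $u\notin K\cup\mathrm{im}(M-1)$. Since $s\ge2$, there is $\phi\ne0$ with $\phi(K)=0$ and $\phi(u)=\delta-1$. If $(M-r)x\in\mathbf F_Qu$, then $(M-1)x\in\mathbf F_Qu$, so that $x\in K$ and $(M-r)x=0$. As $M'-1=r^{-1}(M-r)$ and $ru=\delta u$, it follows that $\ker(M'-1)=K$ and $u\notin\mathrm{im}(M'-1)$. On $W/K$ the map $r-1$ has rank $1$, so $M'$ is not scalar there. Thus $c(M')=c(M)-1$, and (a) holds.

Put $K'=\ker(M'-1)$ and $I'=\mathrm{im}(M'-1)$. Then $K'\not\subset I'$, by dimension, and $u\notin I'$. Hence some hyperplane contains $I'$ but contains neither $u$ nor $K'$. Since $m-m_1\ge2s$, this hyperplane has a subspace $W_2$ of dimension $m-m_1$ with $I'\subset W_2$ and $W_2+K'=W$. Choose a complement $W_1$ of $W_2$ which contains $u$ and also a vector outside $(W_2+\mathbf F_Qu)\cup\ker\phi$. With respect to $W=W_1\oplus W_2$ we have
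$$r=\begin{pmatrix}M_1&*\\0&1\end{pmatrix},\qquad M'=\begin{pmatrix}1&0\\ *&M_2\end{pmatrix}.$$
Here $M_1-1$ has rank $1$ and $\det M_1=\delta$. Since $W_2/(W_2\cap K')=W/K'$, we have $s(M_2)=s(M')$ and $c(M_2)=c(M')\le k-1$.

By 2.3 and the induction hypothesis, $M_i=z_i^{-1}z'_i$ for $i=1,2$, where
$$z_1\in C_{f_1},\quad z'_1\in C_{f'_1},\quad z_2\in C_{f/f_1},\quad z'_2\in C_{f'/f'_1}.$$
Let $\Delta=z'_1\oplus z_2$. Then $z=\Delta r^{-1}$ is block triangular with diagonal blocks $z_1,z_2$, and $z'=\Delta M'$ is block triangular with diagonal blocks $z'_1,z'_2$. Hence $z\in C_f$ and $z'\in C_{f'}$. Since $z^{-1}z'=rM'=M$, the lemma follows.

**Lemma 2.5.** *There is an absolute constant $s_0$ with the following property. Let $M\in GL_m(Q)$ be such that $M-\lambda$ has rank $\ge s_0$ for all $\lambda\in\mathbf F_Q$. If $f,f'\in\mathcal P_m$ are irreducible and $\det M=f'(0)/f(0)$, then $M\in C_f^{-1}C_{f'}$.*

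We use the main theorem of [LT1]: there is an absolute constant $c>0$ such that
$$|\psi(y)|\le\psi(1)^{1-c\log|y^{G_1}|/\log|G_1|}\tag{a}$$
for every finite quasisimple group $G_1$ of Lie type, every irreducible character $\psi$ of $G_1$ and every $y\in G_1$. We may assume that $c\le1$. Fix an integer $t\ge64/c$ and put $s_0=8t$. The hypothesis implies $m\ge s_0$.

Let $G=GL_m(Q)$ and $G_1=SL_m(Q)$, and fix $z\in C_f$, $z'\in C_{f'}$. By Frobenius' formula it suffices to show that
$$\Sigma=\sum_{\chi}\chi(z^{-1})\chi(z')\chi(M^{-1})/\chi(1)$$
is nonzero, where $\chi$ runs over the irreducible characters of $G$.

By Green's description of these characters [G], those which do not vanish at $z$ are of two kinds.

(b) The first kind consists of the products of one of the $Q-1$ linear characters with the unipotent character attached to a partition $(m-i,1^i)$, $0\le i<m$. They have absolute value $1$ at $z$ and at $z'$. Their degree is
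$$Q^{i(i+1)/2}\binom{m-1}{i}_Q\ge Q^{im/2}.$$

(c) A character of the second kind has degree divisible by $\prod_{1\le j\le m,\ d\nmid j}(Q^j-1)$ for some divisor $d>1$ of $m$. This number is at least $Q^{(1-1/d)m(m-2)/2}\ge Q^{m^2/8}$.

We claim:

(d) *If $\chi$ is nonlinear and of one of these kinds, then $|\chi(M)|/\chi(1)\le2\chi(1)^{-16/m}$.*

Let $e$ be the largest dimension of an eigenspace of $M$ over $\mathbf k$. Then $e\le\max(m-s_0,m/2)\le m-4t$. The algebra of matrices commuting with $M$ has dimension at most $em$, and $|G|\ge Q^{m^2-2}$. Therefore $|M^G|\ge Q^{3tm}$.

Let $B$ be the set of $y\in G_1$ with $|y^{G_1}|\le Q^{tm}$. By the rational canonical form, $G$ has at most $2^mQ^m$ classes. Hence $|B|\le Q^{2m}Q^{tm+1}\le Q^{2tm}$.

The irreducible constituents of $\chi|_{G_1}$ have degree at least $\chi(1)/(Q-1)\ge\chi(1)^{1/2}$. So (a) gives
$$|\chi(y)|/\chi(1)\le\chi(1)^{-ct/2m}\le\chi(1)^{-32/m}\qquad(y\in G_1-B).$$
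The proportion of $h\in G$ with $[M,h]\in B$ is at most $|B|/|M^G|\le Q^{-tm}\le\chi(1)^{-32/m}$. By Schur's lemma,
$$\frac{|\chi(M)|^2}{\chi(1)^2}=\frac1{|G|}\sum_{h\in G}\frac{\chi([M,h])}{\chi(1)}\le2\chi(1)^{-32/m},$$
and (d) follows.

The linear characters contribute $Q-1$ to $\Sigma$, by the condition on determinants. By Cauchy–Schwarz and column orthogonality, $\sum_\chi|\chi(z)\chi(z')|\le Q^m-1$. Using (b), (c), (d) we obtain
$$|\Sigma-(Q-1)|\le2(Q-1)\sum_{i\ge1}Q^{-8i}+2Q^{-2m}Q^m<Q-1.$$
Thus $\Sigma\neq0$.

**Lemma 2.6.** *Fix $k\ge1$, and let $m$ be sufficiently large in terms of $k$ alone. For any $\mathcal C,\delta$ as in 2.2 there exists $f\in\mathcal P_m$ which satisfies 2.2(i) and has exactly $k$ irreducible factors, each of degree $\ge\lfloor m/k\rfloor$.*

Write $m=d_1+\dots+d_k$ with $d_i\ge\lfloor m/k\rfloor$. We choose the factors successively. At step $i$, with $d=d_i$, we take the minimal polynomial of an element $\mu\in\mathbf F_{Q^d}$ whose norm to $\mathbf F_Q$ is $\delta$ if $i=1$ and $1$ otherwise. There are at least $Q^{d-1}$ such elements. We discard $\mu$ in the following cases.

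(a) $\mu$ has degree less than $d$. This removes at most $2Q^{d/2}$ elements.

(b) Some conjugate $\mu'$ of $\mu$ lies in $\mathcal C$, or is a root of an earlier factor, or satisfies $\mu'\nu^q\in\mathcal C$ or $\nu\mu'^q\in\mathcal C$ for a root $\nu$ of an earlier factor. This removes at most $19m^2$ elements.

(c) $\mu^{Q^j}\mu^{qQ^{j'}}\in\mathcal C$ for some $0\le j,j'<d$.

For fixed $j,j'$, the expression in (c) is a homomorphism in $\mu$. Its kernel has the form $\{\mu;\ \mu\tau(\mu)=1\}$, with $\tau$ a field automorphism. This kernel is either $\{\pm1\}$ or the group of elements of norm $1$ in the fixed field of $\tau^2$, viewed as a quadratic extension of the fixed field of $\tau$. So (c) removes at most $6m^2(Q^{d/2}+1)$ elements.

For $m$ large in terms of $k$, the total is less than $Q^{d-1}$ for every $Q\ge2$. Hence the choice can be made at each step.

**2.7.** We prove Proposition 2.2. If $M$ satisfies the hypothesis of 2.5, take $f$ from 2.6 with $k=1$.

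Otherwise there is $\lambda\in\mathbf F_Q^*$ with $1\le s(\lambda^{-1}M)<s_0$. Take $f$ from 2.6 with $k=4s_0$, and let $f'$ be as in 2.2(ii). Group the irreducible factors of $f$ in pairs, and group those of $\lambda^{-m}f'(\lambda T)$ in corresponding pairs. For $m$ large, Lemma 2.4 applies to these two polynomials and to $\lambda^{-1}M$. Multiplying by $\lambda$ gives $M\in C_f^{-1}C_{f'}$.

## 3. Proof of Theorem 1.2

**3.1.** Let $S$ be alternating of degree $n\ge5$, $n\ne6$, so that $A$ is the symmetric group. If $a,b$ are both even, then $\mathcal K(a,b)=S$ by [O]. Otherwise we may assume by 1.5(a) that $a$ is odd.

By [B], every $g\in S$ is a product of two $l$-cycles whenever $\lfloor3n/4\rfloor\le l\le n$. Take $l\in\{n-1,n\}$ even. Then $g=[x,y]$, where $x$ is an $l$-cycle and hence odd. Replacing $y$ by $xy$ if necessary, we get $y\in bS$. Thus $S\notin\mathcal E$.

**3.2.** It remains to treat the groups of Lie type, and we may disregard finitely many of them. Let $\mathbf G$ be a simple adjoint group over $\mathbf k$ with a Steinberg endomorphism $F$, such that $S$ is the derived group of $\hat S=\mathbf G^F$. Fix a pinning compatible with $F$. Let $\mathbf T$ be its maximal torus and $\mathbf U^\pm$ the corresponding opposite maximal unipotent subgroups. Put
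$$U^\pm=(\mathbf U^\pm)^F,\qquad\hat H=\mathbf T^F,\qquad H=\hat H\cap S.$$
Let $q$ be the absolute value of the eigenvalues of $F$ on the character group of $\mathbf T$.

We recall the following facts from [GLS, 2.5]. We have $\hat S=S\hat H$ and $A=\hat S\rtimes E$, where $E$ is the group of field and graph automorphisms. The group $E$ normalizes $\hat H$ and $U^\pm$. If $\mathbf G$ is split and simply laced, then $E=\Phi\times\Gamma$, where $\Phi$ is the cyclic group of field automorphisms and $\Gamma$ is the group of pinned automorphisms of $\mathbf G$. In all other cases $E$ is cyclic, and we put $\Gamma=\{1\}$.

By 1.5 it suffices to show that $g\in\mathcal K(a,b)$ when

(a) $a\in\hat H\Gamma$, $\ b\in\hat HE$, $\ g\in[a,b]S$, $\ g\ne1$.

We assume (a) from now on. Then $g\in\hat S$, except possibly in split type $D_4$, where we may have $g\in\hat S\gamma$ with $\gamma\in\Gamma$ of order $3$.

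**3.3.** The following is the theorem of Ellers and Gordeev on Gauss decomposition with prescribed semisimple part, in the form which allows diagonal automorphisms (see [EG], [CEG]).

(a) *If $g\in\hat S-\{1\}$ and $h\in\hat H\cap gS$, then $g$ is $S$-conjugate to an element of $U^-hU^+$.*

We need a supplement.

(b) *Let $\mathbf G$ be split of type $D_4$, with $q$ sufficiently large, and let $\gamma\in\Gamma$ have order $3$. If $g\in\hat S\gamma$ and $h\in\hat H\gamma\cap gS$, then $g$ is $S$-conjugate to an element of $U^-hU^+$.*

The set $\hat H\gamma\cap gS$ is a single coset of $H$. Let $\mathcal H$ be the set of its elements for which the conclusion holds. For $q$ large, $\Omega=U^-HU^+$ contains more than half of the elements of $S$. Hence $S=\Omega^{-1}\Omega=U^+U^-HU^+$. Conjugating away the first factor shows that $\mathcal H\ne\emptyset$.

Let $J$ be a $\gamma$-orbit of simple roots. Let $S_J$ be generated by the root subgroups of $S$ belonging to $\pm J$, and put $U_J^\pm=U^\pm\cap S_J$. Let $H_J$ be generated by the groups $\check\alpha(\mathbf F_q^*)$, $\alpha\in J$. The group $S_J$ normalizes the unipotent radicals of the two opposite parabolic subgroups defined by $J$. Hence, if $h\in\mathcal H$ and every element of $U_J^-hU_J^+$ is $S_J$-conjugate into $U_J^-h'U_J^+$, then $h'\in\mathcal H$.

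Let $J$ be the orbit with three elements, and let $h\in\mathcal H$, $h'\in hH_J$. Then $S_J=X_0X_1X_2$, where the $X_i$ are commuting images of $SL_2(q)$ permuted cyclically by $h'$. By 1.7(a), any element of $hS_J=h'S_J$ is $S_J$-conjugate to $h'w$ for some $w\in X_0$. Every element of $SL_2(q)$ is a product of four unitriangular matrices, alternately lower and upper. So $w=w_1w_0$ with $w_0,w_1\in(U^-\cap X_0)(U^+\cap X_0)$. By 1.7(a) again,
$$h'w\ \sim_{S_J}\ h'w_0w_1^{h'^{-1}}\in U_J^-h'U_J^+.$$
Thus $\mathcal HH_J=\mathcal H$.

Let $J'$ be the orbit consisting of the central node. Any $h\in\mathcal H$ acts on $S_{J'}$ as a diagonal matrix $d\in GL_2(q)$. After multiplying $h$ by an element of $H_J$ we may assume that $d$ is not scalar. Then $u^-du^+$ is not scalar for any lower and upper unitriangular $u^-,u^+$. A nonscalar $2\times2$ matrix is $SL_2(q)$-conjugate to a matrix with any prescribed upper left entry. It follows that $hH_{J'}\subset\mathcal H$. Since $H=H_{J'}H_J$, this proves (b).

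**3.4.** We claim:

(a) *$\mathcal E$ contains only finitely many groups of Lie type of any given rank.*

Fix the type, and let $q$ be large. Let $\mathcal X$ be the character group of $\mathbf T$. On $\mathcal X\otimes\mathbf R$ the map $F$ is $q$ times an isometry. So the length of the shortest nonzero element of $(F-1)\mathcal X$ tends to infinity with $q$. Now $(F-1)\mathcal X$ is the group of characters trivial on $\hat H$, and $|\hat H/H|$ is bounded. Hence the restriction to $H$ of any fixed nonzero element of $\mathcal X$ has order tending to infinity with $q$.

For $t\in H$ we have $(ta)^6\in\hat H$. If $\alpha$ is a positive root, then
$$\alpha((ta)^6)=\alpha'(t)\,\alpha(a^6),$$
where $\alpha'$ is a sum of six positive roots and hence is nonzero. The proportion of $t\in H$ for which this value is $1$ therefore tends to $0$. So for $q$ large there is $z\in Ha$ with $\alpha(z^6)\ne1$ for every root $\alpha$.

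Such a $z$ centralizes no element $\ne1$ of $U^\pm$. By 3.3, $g$ is $S$-conjugate to an element of $U^-[z,b]U^+$. By 1.6 we have $g\in\mathcal K(a,b)$, and (a) follows.

**3.5.** From now on $q$ is arbitrary and the rank is large. In particular $\mathbf G$ is classical, and $h:=[a,b]$ lies in $\hat H$. We define $m$ and $Q$ as follows.

| Case | Group | $m$ | $Q$ |
|---|---|---|---|
| I | $B_n$, $C_n$ | $n$ | $q$ |
| I | $D_n$, split or not | $n-1$ | $q$ |
| II | $A_{n-1}$ nonsplit | $\lfloor n/2\rfloor$ | $q^2$ |
| III | $A_{n-1}$ split, $a\notin\hat H$ | $\lfloor n/2\rfloor$ | $q$ |
| IV | $A_{n-1}$ split, $a\in\hat H$ | $n$ | $q$ |

We assume that $m\ge m_0$, with $m_0$ as in 2.2. In case III we may assume that $b\in\hat H\Phi$, after replacing $b$ by $ab$ if necessary.

We use the standard notation $\epsilon_i$ for the root systems. The pinning and the simple roots $\epsilon_i-\epsilon_{i+1}$ $(1\le i<m)$ define a homomorphism $\iota:SL_m(\mathbf k)\to\mathbf G$. Let $\mathbf L$ be the Levi subgroup generated by $\mathbf T$, by the image of $\iota$ and, in cases II and III, by the transform of this image under the diagram automorphism. Let $V^\pm\subset U^\pm$ be the groups of $F$-fixed points of the unipotent radicals of the two corresponding parabolic subgroups. They are normalized by $a$, $b$ and $\mathbf L^F$, and they are trivial in case IV.

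Define $\pi:SL_m(Q)\to S$ by $\pi(x)=\iota(x)F(\iota(x))$ in case II, and by $\pi(x)=\iota(x)$ otherwise. Let $X$ be the image of $\pi$. In case III the groups $X$ and $X^a$ commute, and we put $Y=XX^a$. In the other cases we put $Y=X$. Then $U^\pm=V^\pm(U^\pm\cap Y)$.

A *matrix* of an element $k\in A$ normalizing $X$ is an element $\dot k\in GL_m(Q)$ such that $\pi(x)^k=\pi(x^{\dot k})$ for all $x\in SL_m(Q)$. If it exists it is unique up to a scalar, and it is scalar exactly when $k$ centralizes $X$. Every element of $\hat HY$ has a matrix.

Put $e=a^2$ in case III and $e=a$ otherwise. Then $e$ has a diagonal matrix $\dot e$, which we fix.

There is an automorphism $\theta$ of $GL_m(Q)$ such that $\pi(x)^b=\pi(\theta(x))$ for $x\in SL_m(Q)$. It is composed of an inner automorphism, a field automorphism and, in case IV, possibly the inverse transpose. Hence $\theta(C_f)=C_{f'}$, with $f'$ of the same type as $f$. If $Q=2$ and we are not in case IV, then $b$ centralizes $X$ and we take $\theta=1$.

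**3.6.** We claim:

(a) *There is $\mathcal C\subset\mathbf k^*$ with $|\mathcal C|\le6$ having the following property. If $x\in SL_m(Q)$ and $\dot ex\in C_f$, where $f\in\mathcal P_m$ avoids $\mathcal C$, then $z=a\pi(x)$ centralizes no element $\ne1$ of $V^\pm$.*

In case IV there is nothing to prove. In the other cases it suffices to show that $z$ or $z^2$ is $\mathbf L$-conjugate to an element of $\mathbf T$ on which no root outside $\mathbf L$ takes the value $1$.

Choose $\kappa\in\mathbf k^*$ with $\det(\kappa\dot e)=1$, and put $w=\kappa\dot ex$. This matrix is diagonalizable, with eigenvalues $\kappa\mu_1,\dots,\kappa\mu_m$, where the $\mu_i$ are the roots of $f$. Below, $\zeta$ is a central element of $\mathbf L$, and $c_1,c_2,c_3$ are nonzero constants. None of them depends on $x$.

In case I, $a\,\iota(\kappa\dot e)^{-1}$ centralizes the image of $\iota$, and its square is in $\mathbf T$. Hence $z^2=\zeta\,\iota(w)^2$. The positive roots outside $\mathbf L$ are among $\epsilon_i+\epsilon_j$, $\epsilon_i$ (in type $B$) and $\epsilon_i\pm\epsilon_n$ (in type $D$), with $i,j\le m$. After diagonalizing $w$, their values on $z^2$ have the form
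$$c_1(\mu_i\mu_j)^2,\qquad c_2\mu_i^2,\qquad c_3\mu_i^2.$$

In cases II and III, the positive roots outside $\mathbf L$ are $\epsilon_i-\epsilon_{n+1-j}$ and, for odd $n$, also $\epsilon_i-\epsilon_{m+1}$ and $\epsilon_{m+1}-\epsilon_{n+1-j}$, with $i,j\le m$. In case II we have $z=\zeta\,\iota(w)F(\iota(w))$, and the values are
$$c_1\mu_i\mu_j^q,\qquad c_2\mu_i,\qquad c_3\mu_j^q.$$
In case III, $e$ commutes with $a$, so that $z^2=e\,\iota(x)^a\iota(x)=\zeta\,\iota(w)\iota(w)^a$. The values are
$$c_1\mu_i\mu_j,\qquad c_2\mu_i,\qquad c_3\mu_j.$$
In each case all these values differ from $1$ as soon as $f$ avoids a suitable set with at most $6$ elements. This proves (a). We fix such a set $\mathcal C$.

**3.7.** We claim:

(a) *Let $k_1,k_2\in\hat HX$ satisfy $k_1ek_2\in e^bX$. Assume that $k_2k_1$ does not centralize $X$, or that $Q=2$ and we are not in case IV. Then there exists $x\in SL_m(Q)$ satisfying the hypothesis of 3.6(a) such that*
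$$k_1e\pi(x)k_2\ \sim_X\ (e\pi(x))^b.$$

The element $e^b$ has matrix $\theta(\dot e)$. Hence the map
$$j:\theta(\dot e)SL_m(Q)\to e^bX,\qquad\theta(\dot e)y\mapsto e^b\pi(y),$$
carries $SL_m(Q)$-conjugate elements to $X$-conjugate elements.

Write $k_1ek_2=e^b\pi(v)$. After rescaling $\dot k_2$ we have $\dot k_1\dot e\dot k_2=\theta(\dot e)v$. Then, for all $x\in SL_m(Q)$,
$$j(\dot k_1\dot ex\dot k_2)=k_1e\pi(x)k_2,\qquad j(\theta(\dot ex))=(e\pi(x))^b.$$
Put $M=\dot k_2\dot k_1$, so that $\dot k_1\dot ex\dot k_2$ is conjugate to $\dot exM$. By 2.1(a) it suffices to find $f$ avoiding $\mathcal C$ and $x\in SL_m(Q)$ such that
$$\dot ex\in C_f,\qquad\dot exM\in\theta(C_f).$$

We have $\det M=\det\theta(\dot e)/\det\dot e$. If $M$ is not scalar, Proposition 2.2 with $\delta=\det\dot e$ provides $f$ and $x$. If $M$ is scalar, our assumption forces $Q=2$, $M=1$ and $\theta=1$. Then any $f$ satisfying 2.2(i) will do. This proves (a).

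**3.8.** After replacing $g$ by an $S$-conjugate we may assume:

(a) *$g\in V^-lV^+$ with $l\in hY$. Moreover $l$ does not centralize $X$, unless $Q=2$ and we are not in case IV.*

In case IV we take $l=g$. In the other cases choose a diagonal matrix $d\in SL_m(Q)$, requiring when $Q>2$ that $\dot hd$ be nonscalar. By 3.3(a) we may assume that $g\in U^-h\pi(d)U^+$. Then $g\in V^-lV^+$, where $l\in hY$ has a matrix $u^-\dot hd\,u^+$ with $u^-,u^+$ lower and upper unitriangular. This matrix is nonscalar if $\dot hd$ is. So (a) holds.

By 1.6 and 3.6(a), we shall have $g\in\mathcal K(a,b)$ once we know the following.

(b) *There exists $x$ satisfying the hypothesis of 3.6(a) such that $zl\sim_Yz^b$, where $z=a\pi(x)$.*

Indeed, (b) says that $l=[z,y]$ for some $y\in bY$.

In cases I, II and IV, (b) is 3.7(a) with $k_1=1$ and $k_2=l$.

In case III write $l=hl_1l_2$, with $l_1\in X$ and $l_2\in X^a$. Put
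$$c=a^b=ah,\qquad k_1=a(hl_2)a^{-1},\qquad k_2=hl_1.$$
Conjugating $g$ by $v\in X$ replaces $k_2$ by $k_2^v$ and leaves $k_1$ unchanged. If $Q>2$, then $k_2$ does not centralize $X$, so the elements $k_2^v$ do not all induce the same automorphism of $X$. We may therefore assume, when $Q>2$, that $k_2k_1$ does not centralize $X$.

For $\xi\in X$ put $w(\xi)=l_2^c\,\xi^hl_1\in X$. By 1.7(a) with $r=2$,
$$a\xi l=c(\xi^hl_1)l_2\ \sim_Y\ c\,w(\xi).$$
Direct calculation gives
$$k_1e\xi k_2=c^2w(\xi),\qquad(e\xi)^b=c^2\xi^b,\qquad(a\xi)^b=c\,\xi^b.$$
In particular $k_1ek_2\in e^bX$. By 3.7(a) there is $\xi=\pi(x)$, with $x$ satisfying the hypothesis of 3.6(a), such that $c^2w(\xi)\sim_Xc^2\xi^b$. By 1.7(b) we get $c\,w(\xi)\sim_Yc\,\xi^b$. Hence $a\xi l\sim_Y(a\xi)^b$, which is (b).

Thus $\mathcal E$ contains no group of Lie type of sufficiently large rank. Together with 3.1 and 3.4(a), this proves Theorem 1.2.

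## 4. Proof of Corollaries 1.3 and 1.4

**4.1.** We prove 1.3. The reduction from a power of $S$ to $S$ itself is a topological version of the extraction of twisted commutators used by Nikolov and Segal [NS].

We use induction on $|N|$. Let $N_1\subset N$ be a minimal normal subgroup of $G$. We can solve the equation first in $G/N_1$ and then lift the solution through $N_1$. So we may assume that $N=S^n$ with $S\notin\mathcal E$.

Let $g\in[a,b]N$. Since $N$ has trivial centre, two elements of one coset of $N$ are equal if they induce the same automorphism of $N$. Hence we may assume that $G=\mathrm{Aut}(N)$. We write its elements as $x=((x_i),\sigma)$, where $x_i\in A$ and $\sigma$ is a permutation of $\{1,\dots,n\}$, with $(xy)_i=x_iy_{i\sigma}$.

Let $\sigma,\tau$ be the permutations belonging to $a,b$, and let $\omega=[\sigma,\tau]$. Choose a point $i$ in each cycle of $\omega$. If the cycle has length $r$, call $g_ig_{i\omega}\cdots g_{i\omega^{r-1}}$ the corresponding *cycle product* of $g$. We have:

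(a) *If $g'\in gN$, and corresponding cycle products of $g$ and $g'$ are $S$-conjugate, then $g\sim_Ng'$.*

Indeed, let $s_i\in S$ conjugate the first cycle product to the second. Define $s_{j\omega}=g_j^{-1}s_jg'_j\in S$ successively along the cycle. After a full turn we return to $s_i$. Doing this for every cycle gives $s\in N$ with $g^s=g'$.

Form the graph with vertices $1,\dots,n$, with an edge $i\to i\sigma$ labelled $a_i$ and an edge $i\to i\tau$ labelled $b_i$ for each $i$. For a path $p$, let $\rho(p)\in A$ be the product of the labels along $p$, a label being inverted when its edge is traversed backwards. To choose $x\in aN$ and $y\in bN$ is to change each label within its coset of $S$. Each cycle of $\omega$ defines a closed path $\zeta$ spelling a power of the commutator word, and $\rho(\zeta)$ is the corresponding cycle product of $[a,b]$.

By (a), it suffices to change the labels so that the value of each $\zeta$ becomes $S$-conjugate to the corresponding cycle product of $g$. We may treat each connected component of the graph separately.

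A component is a finite covering of a bouquet of two circles. It is therefore a deformation retract of a finite covering of a torus with an open disc removed. The boundary circles of this covering are represented by the paths $\zeta_1,\dots,\zeta_k$ which lie in the component. Capping them off gives a branched covering of the torus, which has genus $u\ge1$. So the fundamental group $\Pi$ of the component has a presentation
$$\langle\xi_1,\eta_1,\dots,\xi_u,\eta_u,\lambda_1,\dots,\lambda_k\mid[\xi_1,\eta_1]\cdots[\xi_u,\eta_u]=\lambda_1\cdots\lambda_k\rangle,$$
where $\lambda_j=p_j\zeta_jp_j^{-1}$ for suitable paths $p_j$.

Let $\gamma_j\in\rho(\zeta_j)S$ be the cycle product of $g$ belonging to $\zeta_j$. Put
$$\rho'(\lambda_j)=\rho(p_j)\gamma_j\rho(p_j)^{-1},$$
and let $\rho'$ agree with $\rho$ on $\xi_i,\eta_i$ for $i\ge2$. The relation now prescribes for $[\rho'(\xi_1),\rho'(\eta_1)]$ a value in $[\rho(\xi_1),\rho(\eta_1)]S$. Since $S\notin\mathcal E$, this value is attained with $\rho'(\xi_1)\in\rho(\xi_1)S$ and $\rho'(\eta_1)\in\rho(\eta_1)S$. We obtain a homomorphism $\rho':\Pi\to A$ congruent to $\rho$ modulo $S$.

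The group $\Pi$ is free on the edges outside a spanning tree. Hence $\rho'$ comes from a labelling obtained by changing the labels of those edges within their cosets of $S$. For this labelling the value of $p_j$ lies in $\rho(p_j)S$. Therefore the value of $\zeta_j$ is $S$-conjugate to $\gamma_j$, and 1.3 follows.

**4.2.** We prove 1.4. Since $S\notin\mathcal E$, it suffices to show that, for any subgroup $K$ of $A/S$, the group $[K,K]$ consists of commutators. We may assume that $A/S$ is nonabelian, so that $S$ is of Lie type. We use the description of $A/S$ in [GLS, 2.5.12].

In split type $D_n$ with $n$ even, $A/S$ is the direct product of a cyclic group and a subgroup of the symmetric group of degree $4$. The assertion holds because it holds for every subgroup of that symmetric group.

In all other cases $O=\hat S/S$ is cyclic. Moreover $E$ is either cyclic or of the form $\Phi\times\langle\gamma\rangle$, where $\gamma$ is an involution which inverts $O$. Put $K_1=K\cap O$.

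If $K/K_1$ is cyclic, generated by the image of $k$, then $[K,K]=\{[x,k];\ x\in K_1\}$.

Otherwise $K=\langle K_1,\phi,\tau\rangle$, where $\tau$ maps to $\gamma$. The group $K_1/K_1^2$ has order at most $2$, so
$$[K,K]=K_1^2\cup[\phi,\tau]K_1^2.$$
For $x\in K_1$ we have $[x,\tau]=x^{-2}$ and $[\phi x,\tau]=[\phi,\tau]x^{-2}$. Hence every element of $[K,K]$ is a commutator, and 1.4 follows.
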